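\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,enumitem,hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{claim}{Claim}
\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\e{\varepsilon}
\def\U{{\mathcal U}}
\def\V{{\mathcal V}}
\def\m{{\mathfrak m}}
\def\dist{\operatorname{dist}}
\def\Diff{\operatorname{Diff}}

\title[Shadowing and hyperbolic attractors]{Shadowing, heterodimensional cycles and hyperbolic attractors of $C^1$ generic diffeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Abdenur and D\'iaz (2007) conjectured that a $C^1$ generic diffeomorphism with the shadowing property is hyperbolic. This would follow from the conjecture of Bonatti and D\'iaz that a generic diffeomorphism is hyperbolic unless it has a robust heterodimensional cycle. We prove the part of both conjectures that concerns the orbits of generic points, on closed manifolds of every dimension: for a generic diffeomorphism with the shadowing property, or without robust heterodimensional cycles, the basins of the hyperbolic attractors form an open and dense set. Crovisier and Pujals (2015) reached this conclusion under the additional assumption that no homoclinic tangency can be created by perturbation.
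\end{abstract}

\maketitle

\section{Introduction}
A basic problem of shadowing theory is to decide how much hyperbolicity the shadowing property requires. Axiom A diffeomorphisms with strong transversality have the property \cite{Ro}, and Pilyugin and Tikhomirov \cite{PT} showed that its Lipschitz form characterizes them. Ordinary shadowing tolerates some tangencies. Pilyugin and Sakai \cite{PS} determined which ones for Axiom A diffeomorphisms of surfaces, and Murakami \cite{Mu} found a sufficient homological condition in every dimension. These results assume Axiom A, and the tangencies they allow are not generic. Abdenur and D\'iaz \cite{AD} conjectured that for $C^1$ generic diffeomorphisms the shadowing property itself implies hyperbolicity. They proved this for tame diffeomorphisms, those with finitely many chain recurrence classes.

Their argument shows that a robust heterodimensional cycle generically destroys shadowing. Their conjecture is therefore a consequence of the conjecture of Bonatti and D\'iaz \cite{BD,Bo} that such cycles are the only obstruction to $C^1$ density of hyperbolicity. The difficulty lies near homoclinic tangencies. Crovisier and Pujals \cite{CP} proved that, far from both cycles and tangencies, a generic diffeomorphism has finitely many hyperbolic attractors and their basins are dense. F.~Yang and J.~Yang \cite{YY} have recently announced density of hyperbolicity far from cycles and tangencies, and Shinohara \cite{Shi} has announced it on surfaces. Neither announcement covers the robust tangencies that exist in dimension at least three, and we use neither.

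In this paper, we obtain the density of the basins with no assumption on tangencies.

Let $M$ be a closed Riemannian manifold of dimension $d\geq2$. A diffeomorphism $f$ has the \emph{shadowing property} if for each $\e>0$ there is $\delta>0$ such that, whenever $\dist(f(x_k),x_{k+1})<\delta$ for all $k\in\Z$, some $x$ satisfies $\dist(f^k(x),x_k)<\e$ for all $k$. A \emph{trapping region} is an open set $U$ with $f(\overline U)\subset U$. A \emph{hyperbolic attractor} is a transitive hyperbolic set, possibly a sink, which is the maximal invariant set of a trapping region. The \emph{index} of a transitive hyperbolic set is its stable dimension. Two such sets of different indices form a \emph{heterodimensional cycle} if the unstable set of each meets the stable set of the other. The cycle is \emph{robust} if their continuations form a cycle for all $C^1$ nearby diffeomorphisms. ``Generic'' refers to residual subsets of $\Diff^1(M)$ or of $M$.

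\begin{thm}\label{thm.local}
For a generic $f\in\Diff^1(M)$ and a generic $x\in M$, either $\omega(x)$ is a hyperbolic attractor, or every neighborhood of $\omega(x)$ contains a robust heterodimensional cycle of $f$.
\end{thm}

\begin{cor}\label{cor.global}
If a generic $f\in\Diff^1(M)$ has no robust heterodimensional cycle, then the union of the basins of its hyperbolic attractors is open and dense in $M$.
\end{cor}

Some hypothesis is needed even for the existence of an attractor, by the examples of Bonatti, Li and Yang \cite{BLY}. The second theorem is the application to shadowing.

\begin{thm}\label{thm.shadow}
If a generic $f\in\Diff^1(M)$ has the shadowing property, then every point of an open and dense subset of $M$ converges to a hyperbolic attractor under $f$ and to a hyperbolic repeller under $f^{-1}$.
\end{thm}

We do not prove that the attractors are finite in number, or that the remaining chain recurrence classes are hyperbolic. Thus the two conjectures are not settled here in full.

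The main tool is Proposition \ref{pro.capture}. It closes a typical orbit of an ergodic measure and, at the same time, puts a second orbit on the strong stable manifold of the new periodic orbit. To leave room for the second orbit, we prove in Section \ref{sec.closing} a closing lemma with a lower bound for the distances between the points of the closed orbit. Sections \ref{sec.strong} and \ref{sec.main} then show that, if both alternatives of Theorem \ref{thm.local} fail, the complement of the strong stable bundle over $\omega(x)$ expands volume. This forces strong stable leaves to meet $\omega(x)$ more than once, and such intersections produce a cycle.

\section{Preliminaries}\label{sec.prelim}
In this section, we fix notation and state the known results used most often. We fix $\Lambda\geq1$ with $\|Dg^{\pm1}\|\leq e^\Lambda$ for all $g$ near the diffeomorphism $f$ under study, and put $\m(A)=\|A^{-1}\|^{-1}$.

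We write $x\leadsto y$ if pseudotrajectories of positive length with arbitrarily small jumps go from $x$ to $y$. A \emph{quasi-attractor} is a chain recurrence class with a basis of trapping neighborhoods. It contains every point whose backward orbit converges to it.

An invariant splitting $E\oplus F$ over a compact invariant set is \emph{$\ell$-dominated} if $\|Df^\ell|E_y\|\leq\frac12\m(Df^\ell|F_y)$ for all $y$. Its index is $\dim E$. For fixed $\ell$ this property passes to limits of maps and of sets. Every compact invariant set has a finest dominated splitting. A continuous invariant bundle is uniformly expanded if and only if all its Lyapunov exponents are positive for all ergodic measures.

The exponents of a periodic orbit $P$ are denoted by $\lambda_1\leq\dots\leq\lambda_d$. If $\lambda_k<\min\{0,\lambda_{k+1}\}$, then $W^{ss}_k(P)$ is the $k$-dimensional strong stable manifold. If $P$ is hyperbolic of index $i\geq2$ and $\lambda_{i-1}<\lambda_i$, a point of $W^u(P)\cap W^{ss}_{i-1}(P)\setminus P$ is a \emph{strong homoclinic point}. A \emph{neutral loop} is a periodic orbit with exactly one zero exponent, together with another orbit lying in both its strong stable and strong unstable manifolds.

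\begin{thm}\label{thm.generic}
A generic $f$ and its inverse have the following properties.
\begin{enumerate}[label=\textup{(G\arabic*)},leftmargin=1.1cm]
\item Periodic orbits are hyperbolic, and their invariant manifolds are transverse \textup{(Kupka--Smale)}.
\item If $x\leadsto y$, every neighborhood of $x$ has a positive iterate meeting any given neighborhood of $y$. A chain recurrence class containing a periodic orbit $P$ is its homoclinic class $H(P)$. Every chain recurrence class is a Hausdorff limit of periodic orbits \cite{BC,C1}.
\item For generic $x$, the set $\omega(x)$ is a quasi-attractor. For periodic $P$, the set $\overline{W^u(P)}$ is Lyapunov stable. If $H(P)$ is a quasi-attractor, so is its continuation for generic $g$ near $f$ \cite{MP,CMP,BC,Po}.
\item Periodic orbits of equal index in a homoclinic class are homoclinically related. If two indices occur in the class, an arbitrarily small perturbation creates a cycle between two of its periodic orbits with consecutive indices \cite{ABCDW}.
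\item If $E\oplus F$ is a dominated splitting over a quasi-attractor without periodic points, then $E$ is uniformly contracted or $F$ is uniformly expanded \cite{W1}.
\item Let $E\oplus F$ be a dominated splitting over $H(P)$, with $\dim E$ at most the index of $P$. If $E$ is not uniformly contracted, then $H(P)$ contains periodic orbits whose largest exponent in $E$ is arbitrarily close to $0$ \cite{W2}.
\end{enumerate}
\end{thm}

We use Hayashi's connecting lemma \cite{H} for several disjoint perturbation boxes, as in \cite{BC}. For the uniformity in $g$, see \cite{Wen,C1}.

\begin{thm}\label{thm.connect}
For each neighborhood $\U$ of $f$ there are $N_0\geq1$, $\theta_0,r_0>0$ and a neighborhood $\V$ of $f$ as follows. Let $g\in\V$. Consider finitely many closed balls $B(z_j,r_j)$, $r_j\leq r_0$, whose iterates of orders $0,\dots,N_0$ are all pairwise disjoint. Let $x_0,\dots,x_n$ be such that, for each $k$, the points $g(x_k)$ and $x_{k+1}$ are equal or lie in the same $B(z_j,\theta_0r_j)$. If $x_0$ and $x_n$ are outside these iterates, then $x_n$ is on the forward orbit of $x_0$ for some $g'\in\U$ which equals $g$ outside them.
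\end{thm}

We call such a pseudotrajectory \emph{admissible}. The union of the iterates of one ball is a \emph{tube}.

The next two results change the derivative along a periodic orbit. The first is Gourmelon's form of Franks' lemma.

\begin{thm}[\cite{G}]\label{thm.franks}
Let $(A_\tau)_{0\leq\tau\leq1}$ be a path of cocycles over a periodic orbit $P$ of $g$, of diameter less than $\eta$, with $A_0=Dg$. There is an $O(\eta)$-perturbation $g'$, equal to $g$ on $P$ and outside an arbitrarily small neighborhood of $P$, with $Dg'=A_1$ over $P$. If a strong stable or strong unstable space of a given dimension exists for all $\tau$, then any given compact subset of the corresponding manifold, disjoint from $P$, can be kept in that manifold. This can be done for several manifolds at once.
\end{thm}

\begin{thm}[{\cite[Section 4]{BB}}]\label{thm.mix}
For each $\eta>0$ there is $\ell$ as follows. Consider a periodic cocycle of dimension $n\leq d$ and period at least $\ell$, bounded with its inverse by $e^\Lambda$. Let $\lambda'_1\leq\dots\leq\lambda'_n$ satisfy
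\[
\lambda'_1+\dots+\lambda'_k\geq\lambda_1+\dots+\lambda_k\qquad(1\leq k\leq n),
\]
with equality when $k=n$ or $k$ is the index of an $\ell$-dominated splitting. Then a path of diameter less than $\eta$, along which these partial sums are monotone, leads to a cocycle with real eigenvalues and exponents $\lambda'_1,\dots,\lambda'_n$.
\end{thm}

A cocycle with real eigenvalues is triangular in orthonormal frames. Its exponents can therefore be changed independently by small amounts at a small cost. The same holds for a simple exponent of any periodic cocycle.

\begin{thm}[\cite{BD}]\label{thm.BD}
If $g$ has a neutral loop, or a cycle between periodic orbits of consecutive indices, then an arbitrarily small perturbation has a robust heterodimensional cycle in any given neighborhood of it.
\end{thm}

Finally, let $\mu$ be ergodic with entropy $h>0$. The return time theorem \cite{OW,DW} says that for small $\e>0$, almost every $y$ and all large $n$,
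\begin{equation}\label{eq.return}
\max_{0\leq j<n}\dist(f^{k+j}(y),f^j(y))>\e\qquad(0<k<e^{hn/2}).
\end{equation}
In particular $\dist(f^q(y),y)\geq e^{-o(q)}$ as $q\to\infty$.

\section{A closing lemma with separation}\label{sec.closing}
In this section and the next, $\nu$ is a nonatomic ergodic measure with support $K$, and we assume the following.
\begin{itemize}[leftmargin=1cm]
\item[\bf(A)] There is a dominated splitting $T_KM=E^-\oplus E^c\oplus E^+$ in which $E^+$ is uniformly expanded and $E^c\neq0$ has no dominated splitting. The smallest exponent $\chi$ of $\nu$ in $E^c$ is nonpositive and the largest is nonnegative.
\end{itemize}
The bundles $E^\pm$ may be zero. We start with a form of Pugh's algebraic lemma \cite{Pu}.

\begin{lem}\label{lem.pugh}
Let $T_n:V\to V_n$, $n\geq1$, be isomorphisms between Euclidean spaces, and let $0<\kappa<1$. There are a norm $\|\cdot\|$ on $V$ and an integer $N$ such that, whenever $\|v\|\leq1$, there are vectors $v_0=v,v_1,\dots,v_N=0$ with
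\[
\|v_n\|\leq1+\kappa,\qquad |T_n(v_n-v_{n-1})|\leq\kappa\min_{\|u\|=1}|T_nu|.
\]
\end{lem}
\begin{proof}
We use induction on $\dim V$, the case $V=0$ being trivial. Let $u_n$ be a unit vector most contracted by $T_n$, and let $u_*$ be a limit point of $(u_n)$. The induction hypothesis for the maps $u_*^\perp\to V_n/\R T_nu_*$ and $\kappa/2$ gives a norm on $u_*^\perp$ and an integer $N'$. Extend the norm by $\|u+\tau u_*\|=\max\{\|u\|,|\tau|/R\}$. For large $R$ and $n\leq N'$, the minimum in the statement is at least the one for the quotient map.

Lift each step of the quotient sequence so that its image under $T_n$ is orthogonal to $T_nu_*$. The $u_*$-coordinate changes by an amount bounded independently of $R$. For large $R$ we thus reach a vector $\tau u_*$, and all norms so far are at most $1+\kappa/2$.

Choose $k$ with $2R/k\leq\kappa\min_{\|u\|=1}|u|$. Then choose a set $I$ of $k$ indices $n>N'+1$ with $u_n$ very close to $u_*$. At step $N'+1$, move to $(\tau/k)\sum_{n\in I}u_n$. This step is as small as we wish. At each step $n\in I$, subtract $(\tau/k)u_n$. This is allowed by the choice of $u_n$ and $k$.
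\end{proof}

Fix $\e>0$ such that the exponents in $E^-$ are less than $-2\e$, and put $c_*=\e/(\Lambda+\e)$. Fix a Borel set $G\subset K$ with $\nu(G)>1-c_*/4$ and a constant $C_G$ such that, for $y\in G$ and $n\geq0$,
\begin{equation}\label{eq.G}
\|Df^n|E^-_y\|\leq C_Ge^{-2\e n},\qquad \m(Df^n|E^c_y\oplus E^+_y)\geq C_G^{-1}e^{(\chi-\e)n}.
\end{equation}
The following proposition refines Ma\~n\'e's ergodic closing lemma \cite{Ma}. The essential point is that $c$ does not depend on $\kappa$.

\begin{pro}\label{pro.closing}
There is $c>0$ as follows. Let $\kappa>0$ and let $Y$ be a Borel set with $\nu(Y)>1-c_*/4$. There is $C_\kappa$ such that, for arbitrarily small $t>0$, one can find $y\in Y$, a sequence $p_0,\dots,p_q=p_0$, a nonempty set $J$ of integers in $[1,C_\kappa]$, and numbers $s_n>0$ with the following properties, where $y_n=f^n(y)$ and $j_*=\max J$.
\begin{enumerate}[label=\textup{(\arabic*)},leftmargin=0.8cm]
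\item $p_n=f(p_{n-1})$ for $n\notin J$, $p_n=y_n$ for $j_*\leq n\leq q$, and $\dist(p_n,y_n)\leq C_\kappa t$ for all $n$.
\item For $j\in J$ we have $y_j\in G$, $\dist(p_j,f(p_{j-1}))\leq\kappa s_j$, and $s_{j+k}\geq c\,e^{(\chi-\e)k}s_j$ for $k\geq0$.
\item $\dist(p_n,p_l)\geq c\,s_n$ for distinct $n,l\in[0,q)$.
\item $C_\kappa^{-1}te^{-\e n}\leq s_n\leq C_\kappa t$, and $q\to\infty$ as $t\to0$.
\end{enumerate}
\end{pro}
\begin{proof}
For $T\geq1$ put $\rho_T(y)=\min_{1\leq n\leq T}\dist(y,f^n(y))$ and
\[
\Pi_T=\{y:\rho_T(f^n(y))\geq e^{-\e n}\rho_T(y)\text{ for all }n\geq0\}.
\]

\begin{claim}\label{claim.pliss}
$\nu(\Pi_T)\geq c_*$.
\end{claim}
This is Pliss' argument. The function $\log\rho_T\circ f-\log\rho_T$ is bounded by $\Lambda$, and its Birkhoff averages tend to $0$ almost everywhere by recurrence. Hence $b_n=\inf_{k\geq n}(\log\rho_T(f^k(y))+\e k)$ satisfies $b_n/n\to\e$. Moreover $b_{n+1}-b_n\leq\Lambda+\e$, and $b_{n+1}=b_n$ unless $f^n(y)\in\Pi_T$. The ergodic theorem gives the claim.

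Let $\theta=2^{-b}$, where the large integer $b$ depends only on $d$ and $c_*$ and is chosen in Claim \ref{claim.crowded}. For almost every $y$, apply Lemma \ref{lem.pugh} with constant $\min\{\kappa/2,\theta/4\}$ to the maps $Df^n|E^c_y\oplus E^+_y$, using only the times $n\geq1$ with $f^n(y)\in G$. Choose $N$ such that, on a set of measure greater than $1-c_*/2$, only times $n\leq N$ are needed and $f^N(y)\in G$. For $y$ in this set define
\begin{align*}
m_n&=\min\{|Df^nv|:v\in E^c_y\oplus E^+_y,\ \|v\|=1\}&&(n\leq N),\\
m_n&=e^{-\e(n-N)}m_N&&(n>N).
\end{align*}
Extend the norm to $T_yM$ by
\[
\|v^-+v\|=\max\{|Df^Nv^-|/m_N,\ \|v\|\},\qquad v^-\in E^-_y.
\]
For $n\leq N$ we have $m_N\geq m_n\,\m(Df^{N-n}|E^c\oplus E^+)$. Hence domination gives
\begin{equation}\label{eq.thick}
|Df^nv|\geq c_1m_n\|v\|\qquad(v\in T_yM,\ n\leq N),
\end{equation}
where $c_1$ depends only on the splitting.

Choose $j_*>N$ with $f^{j_*}(y)\in G$ and $2C_Ge^{-\e(j_*-N)}\leq\kappa$. Let $J$ consist of $j_*$ and the times in $[1,N]$ at which $y$ visits $G$. Given $\|v_0\|\leq1$, move its component in $E^c\oplus E^+$ to zero by Lemma \ref{lem.pugh}, and delete its component in $E^-$ at time $j_*$. The resulting sequence $(v_n)$ changes only at times $j\in J$ and satisfies
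\begin{gather}
\|v_n\|\leq1+\theta/4,\qquad |Df^j(v_j-v_{j-1})|\leq\kappa m_j/2,\label{eq.path}\\
|Df^nv_n|\leq C_Ge^{-\e(n-N)}m_n\qquad(n\geq N).\label{eq.tail}
\end{gather}

We now make these data locally constant. Identify a small neighborhood of $y$ with a subset of $T_yM$. For $u,u'$ in it and $n\leq j_*$, the distance $\dist(f^n(u),f^n(u'))$ is within a factor $2$ of $|Df^n_y(u-u')|$. Choose finitely many disjoint compact sets $Z_i$ without periodic points, of total measure greater than $1-c_*/2$, such that $J$ is constant on $Z_i$ and $Z_i$ lies in the neighborhood of a point with the same $J$. On $Z_i$ we use the chart, the norm and the numbers $m_n$ of that point. Take pairwise disjoint neighborhoods $V_i$ of the $Z_i$ inside these charts.

For $y\in Z_i$ let
\[
D(y)=\{\|f^n(y)-y\|:1\leq n\leq T,\ f^n(y)\in V_i\},\qquad r(y)=\inf D(y).
\]
Fix $r_*$ so small that $V_i$ contains the $3r_*$-neighborhood of $Z_i$ for this norm. Call $y$ \emph{crowded} if $r(y)<r_*$ and $D(y)$ meets every open subinterval of $[r(y),2r(y)]$ of length $\theta r(y)$.

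\begin{claim}\label{claim.crowded}
The crowded points have measure at most $C_d\,b\,2^{-b}$, where $C_d$ depends only on $d$. We choose $b$ so that this is less than $c_*/8$.
\end{claim}
Choose linear coordinates on $V_i$ in which $\|\cdot\|$ is within a factor $d$ of the maximum norm. Take an orbit segment of length $2T$. Let $S_i$ be its part in $V_i$, and let $n_k$ be the number of dyadic cubes of side $2^{-k}$ meeting $S_i$.

Let $y\in Z_i$ be a crowded point in the first half of the segment, with $2^{-k}\leq r(y)<2^{-k+1}$. The ball of radius $2r(y)$ about $y$ contains at least $2^b/4$ points of $S_i$ that are $2^{-k-b}$-separated. So, for large $b$, some cube of side $2^{-k}$ meeting this ball contains at least $1+2^b/C_d$ occupied cubes of side $2^{-k-b}$. The points $y$ with a given $k$ are $2^{-k}$-separated by the definition of $r$, so each cube is used by a bounded number of them. After increasing $C_d$, their number is at most $C_d2^{-b}(n_{k+b}-n_k)$. The sum over $k$ is at most $C_d\,b\,2^{-b}\#S_i$. Summing over $i$ and integrating over the initial point of the segment proves the claim.

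By recurrence, $r(y)\to0$ almost everywhere as $T\to\infty$. By the two claims, for large $T$ there is a point $y\in Y\cap Z_i\cap f^{-N}(\Pi_T)$ which is not crowded and has $r=r(y)$ as small as we wish. Take $t\in[r,2r]$ with $D(y)\cap(t,t+\theta r)=\emptyset$. Let $q\leq T$ be the first positive time with $y_q\in V_i$ and $\|y_q-y\|\leq t$. All earlier returns are at distance at least $(1+\theta/2)t$ from $y$ in this norm. Put
\[
v_0=(y_q-y)/t,\qquad p_n=f^n(y+tv_n),\qquad s_n=tm_n .
\]
Properties (1), (2) and (4) follow from \eqref{eq.G}, \eqref{eq.path}, $\chi\leq0$, and the absence of periodic points in the compact set $Z_i$.

It remains to prove (3). Fix $n_2>j_*$, independent of $t$, such that $m_n\leq m_l$ whenever $l<n$ and $n\geq n_2$. For $l<n<n_2$, the distance between $p_l$ and $p_n$ is bounded below independently of $t$. So it suffices to prove $\dist(p_l,y_n)\geq cs_l$ for $l<n<q$.

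We have $y_n=f^l(y_{n-l})$. The point $y_{n-l}$ lies outside the ball of radius $\theta t/4$ about $y+tv_l$. Thus \eqref{eq.thick} gives the estimate for $l\leq N$. It also gives it for $N<l\leq N+n_1$, with the loss of a factor $e^{-\Lambda n_1}$, for any fixed $n_1$. For the remaining $l$, note that \eqref{eq.thick} implies $\rho_T(y_N)\geq c_1m_Nr/2\geq c_1s_N/4$. Since $y_N\in\Pi_T$,
\[
\dist(y_l,y_n)\geq\rho_T(y_l)\geq c_1s_l/4 .
\]
By \eqref{eq.tail}, $\dist(p_l,y_l)\leq2C_Ge^{-\e n_1}s_l$. This is at most $c_1s_l/8$ for a suitable $n_1$ independent of $\kappa$, and (3) follows.
\end{proof}

\section{Capturing an orbit by a stable manifold}\label{sec.capture}
In this section, we lead a second orbit towards the periodic orbit of Proposition \ref{pro.closing}. A \emph{$\delta$-chain} of $g$ is a finite sequence of nonzero vectors $w_k\in T_{g^k(y)}M$ with
\[
|w_{k+1}-Dg\,w_k|\leq\delta|Dg\,w_k|.
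\]
The first lemma is a variant of the exchange of directions used by Ma\~n\'e and by Bochi and Viana \cite{BV}.

\begin{lem}\label{lem.exchange}
For $0<\delta<1/2$ there is $\ell$ as follows. If $n\geq\ell$ and the unit vectors $u,v\in T_yM$ satisfy $|Dg^nv|\geq e^{-\delta^2n/2}|Dg^nu|$, then a $\delta$-chain goes from $u$ to a multiple of $Dg^nv$.
\end{lem}
\begin{proof}
Let $u_k,v_k$ be the iterates. If the sine of their angle is at most $\delta$ for some $1\leq k\leq n$, project $u_k$ onto $\R v_k$ and continue by $Dg$. Otherwise $|u_k+\tau v_k|\geq\delta|\tau v_k|$ for all $\tau$ and $1\leq k\leq n$. Put $\tau_k=\delta e^{-2\Lambda}(1+\delta^2)^{k-1}$, $w_0=u$, $w_k=u_k+\tau_kv_k$ for $0<k<n$, and $w_n=\tau_{n-1}v_n$. All steps but the last are allowed by the choice of $\tau_k$. The last is allowed because $|u_n|\leq\delta^2\tau_{n-1}|v_n|$ for large $n$.
\end{proof}

Let $H_1,\dots,H_l$ be the Oseledets spaces of $\nu$ in $E^c$, ordered by increasing exponent.

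\begin{lem}\label{lem.steer}
For $0<\delta<1/2$, almost every $y$ and all large $L$, every nonzero vector of $E^-_y\oplus E^c_y$ can be joined by a $\delta$-chain of $f$ to every line of $E^c_{f^L(y)}$.
\end{lem}
\begin{proof}
Lemma \ref{lem.exchange} gives two kinds of moves. First, by Oseledets' theorem, after a long time every nonzero vector of $E^-\oplus H_{\leq a}$ can be joined to every line of $H_{\geq a}$. Second, let $a\geq2$ and let $n$ be large. The splitting $H_{<a}\oplus H_{\geq a}$ fails to be $n$-dominated on a set of positive measure, since otherwise it would extend to a dominated splitting of $E^c$ over $K$. At a visit to this set, some line of $H_{\geq a}$ can be joined to some line of $H_{<a}$.

Starting from any vector, we thus reach successively every line of $H_l$, some line of $H_{<l}$, every line of $H_{\geq l-1}$, and so on, until we reach every line of $E^c$. The times of the moves depend only on $y$.
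\end{proof}

\begin{lem}\label{lem.group}
In Theorem \ref{thm.connect}, after shrinking $\V$ and $r_0$, there is $\delta>0$ as follows. Let $g\in\V$ have a periodic orbit $P=(p_k)$ of period $q$. Let $(w_k)$ be a $3\delta$-chain along $P$ with
\begin{equation}\label{eq.room}
|w_k|\leq\min\{r_0,\tfrac1{10}\dist(p_k,P\setminus\{p_k\})\},\qquad |w_{k+q}|\leq\tfrac12|w_k|.
\end{equation}
Suppose that the last $2N_0+1$ points $z_k=\exp w_k$ lie on a strong stable manifold of $P$. Then an admissible pseudotrajectory goes from the first $z_k$ to an orbit in that manifold, and its tubes lie in $\bigcup_kB(z_k,|w_k|/10)$.
\end{lem}
\begin{proof}
By \eqref{eq.room}, the balls $B(z_k,|w_k|/10)$ are pairwise disjoint. If $\V$ and $r_0$ are small, then $\dist(g^i(z_k),z_{k+i})\leq C\delta|w_{k+i}|$ for $i\leq N_0+1$, where $C$ depends only on $N_0$ and $\Lambda$. Follow $g$, and jump back to $z_k$ once every $N_0+1$ steps, as long as $N_0$ further terms remain. At such a time use the ball $B(z_k,\beta|w_k|)$. Choose first $\beta$ and then $\delta$ small. Then the $i$-th iterate of this ball lies in $B(z_{k+i},|w_{k+i}|/10)$ for $i\leq N_0$, and the jump lies in $B(z_k,\theta_0\beta|w_k|)$.
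\end{proof}

We denote by $W^{uu}$ the strong unstable manifolds tangent to $E^+$.

\begin{pro}\label{pro.capture}
Let $f$ satisfy \textup{(G1)} and \textup{(G2)}, and let $\nu$ satisfy \textup{(A)}. Let $a$ be the mean of its exponents in $E^c$, and let $Q$ be the chain recurrence class containing $K$. Let $\U$ be a neighborhood of $f$ and $\eta>0$.
\begin{enumerate}[label=\textup{(\arabic*)},leftmargin=0.8cm]
\item Suppose that $x\leadsto K$, and let $B$ be a neighborhood of $x$. Some $g\in\U$ has a hyperbolic periodic orbit $P$, $\eta$-close to $K$, with $W^s(P)\cap B\neq\emptyset$. If $a\leq0$, its index can be taken to be $\dim(E^-\oplus E^c)$. If $a\geq0$, its index can be taken to be $i=\dim E^-+1$, with $\lambda_i>-\eta$.
\item Suppose that $a\leq0$, $\dim E^c\geq2$ and $E^+\neq0$. Suppose also that either $W^{uu}(y)\subset Q$ for all $y\in K$, or $\nu$ has positive entropy and $W^{uu}(y)\cap Q\neq\{y\}$ almost everywhere. Then some $g\in\U$ has a neutral loop whose periodic orbit is $\eta$-close to $K$.
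\end{enumerate}
\end{pro}
\begin{proof}
{\bf Step 1: the constants.} Take $N_0,\theta_0,r_0,\V,\delta$ from Theorem \ref{thm.connect} and Lemma \ref{lem.group}. Take $\e<\delta/3$ as in Section \ref{sec.closing}. Choose $G$, $C_G$ and $L$ so that, besides \eqref{eq.G}, each $y\in G$ satisfies Lemma \ref{lem.steer} with this $L$ and
\begin{equation}\label{eq.H1}
\|Df^n|H_1(y)\|\leq C_Ge^{(\chi+\e)n}\qquad(n\geq0).
\end{equation}
Choose $Y$ so that the empirical measures and the growth rates of the singular values of $Df^n$ converge uniformly on $Y$. Under the second hypothesis of (2), there is a set $S$ of positive measure whose points $y$ have a point of $Q\cap W^{uu}_{\rm loc}(y)$ at distance bounded below. In that case we also require uniformity on $Y$ for the frequency of visits to $S$ and for the bound $\dist(f^n(y),y)\geq e^{-o(n)}$.

Take a neighborhood $V$ of $K$ so small that a thin expanding cone field about $E^+$ is defined near $\overline V\cup f^{-1}(\overline V)$. By (G1), we may assume that the compact set $X=f^{-1}(\overline V)\setminus V$ contains no point of period at most $N_0$. Then there is $r_1>0$ such that, for $g$ near $f$, every ball of radius $r_1$ centered in $X$ defines a tube at distance at least $r_1$ from $K$. In (1), if $x\notin K$, we shrink $B$ and $V$ so that $B$ is disjoint from $V$ and from all these tubes.

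{\bf Step 2: closing.} Apply Proposition \ref{pro.closing}, with $\kappa$ small and then $t$ small. The open balls $B(p_j,\sqrt\kappa\,s_j)$, $j\in J$, are pairwise disjoint, and each contains only one point of $P=\{p_n\}$. We call them the \emph{cores}. Take a diffeomorphism $\phi$ supported in the cores, $O(\sqrt\kappa)$-close to the identity, with $\phi(f(p_{j-1}))=p_j$ for $j\in J$. Then $P$ is a periodic orbit of $g=\phi\circ f$, and it tends to $K$ in the Hausdorff metric as $t\to0$.

{\bf Step 3: the incoming orbit.} In (1), if $x\in K$, then $P$ meets $B$ and only Step 4 is needed. Otherwise (G2) gives $x_0\in B$ whose forward $f$-orbit enters a core.

In (2), we first choose $z\in Q\cap W^{uu}_{\rm loc}(y_{j_*})$, different from $y_{j_*}$ and within half the radius of its core. We require that, for some $k_*\leq q/2$,
\begin{equation}\label{eq.far}
\dist(f^{k_*}(z),y_{j_*+k_*})/t\to\infty\qquad(t\to0).
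\end{equation}
Under the first hypothesis, take $z$ at half the radius. Under the second, choose $k_*\in[q/3,q/2]$ with $y_{j_*+k_*}\in S$, and pull back the point provided by $S$. It is exponentially close to $y_{j_*}$, whereas $C_\kappa t\geq\dist(y_q,y)\geq e^{-o(q)}$. By (G2), there is $x_0$ arbitrarily close to $z$ whose forward $f$-orbit enters a core again.

In both cases let $n\geq1$ be the first entrance time, and put $x_k=g^k(x_0)$. Then $x_k=f^k(x_0)$ for $k<n$, and $x_n$ lies in the core of some $p_j$. None of these points is on $P$.

{\bf Step 4: the exponents.} The orbit $P$ has a dominated splitting close to that of $K$. Let $A$ be the return map on its center bundle, and let $d_c=\dim E^c$. The singular values of $Dg^q_{p_0}$ and $Df^q_y$ agree up to factors independent of $t$. Hence
\[
\log|\det A|=d_c\,a\,q+o(q),\qquad \|A^{\pm1}\|\geq e^{-o(q)}.
\]
Let $u$ be a unit vector most expanded by $A$, and $v=Au/|Au|$. For any $\eta'>0$, one of the maps $(I\pm\eta'uv^{\mathsf T})A$ has trace at least $\eta'\|A\|$ in absolute value. So a small change makes the largest center exponent at least $-o(1)$ (compare \cite{ABC}). Using $A^{-1}$, we can instead make the smallest one at most $o(1)$.

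For each fixed $\ell$, the center bundle has no $\ell$-dominated splitting once $\kappa$, $\eta'$ and $t$ are small. By Theorem \ref{thm.mix}, we can therefore make its eigenvalues real and its exponents close to $(a,\dots,a)$. If $d_c\geq2$, put $a'=d_ca/(d_c-1)$. Then we can also make them close to $(0,a',\dots,a')$ when $a\geq0$, and to $(a',\dots,a',0)$ when $a\leq0$. A further small change gives the exponents required in (1). In (2), it makes the largest center exponent zero and the others negative. In each case we make the smallest center exponent negative and simple, and we let $W$ be the strong stable manifold of $P$ of dimension $\dim E^-+1$.

Realize this cocycle by Franks' lemma in a neighborhood of $P$ that misses $x_0,\dots,x_n$. We keep the name $g$.

In (2), we make one more change. Put $\rho=\dist(x_0,p_{j_*})$. The local manifold $W^{uu}(p_{j_*})$ of $g$ has a point $x'$ with $\dist(x',x_0)/\rho$ as small as we wish. Compose $g$ with a diffeomorphism close to the identity, supported in $B(x_0,\rho/2)$, that sends $x'$ to $x_0$. This ball lies in a core. It misses the backward iterates of $x'$, by backward contraction and Proposition \ref{pro.closing}(3). Thus now $x_0\in W^{uu}(P)$. The points $x_1,\dots,x_{n-1}$ are unchanged, and $x_n$ remains in its core.

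All perturbations so far are arbitrarily small, so $g\in\V$.

{\bf Step 5: removing the unstable component.} We choose a disc $\Delta$ through $x_n$, tangent to the cone field, of radius bounded below independently of $\kappa$ and $t$. If $E^+=0$, it is the point $x_n$.
\begin{itemize}[leftmargin=0.5cm]
\item Suppose that some $x_k$ is outside $V$. The last such point belongs to $X$. Take a disc through it, of fixed radius, inside $B(x_k,\theta_0r_1)$, and take $\Delta$ in its image. Each point of $\Delta$ is reached from $x_0$ by one admissible jump.
\item Otherwise, in (1), take $\Delta$ in the image of a disc of fixed radius through $x_0$ contained in $B$. This is possible if $x_0$ was chosen in a fixed smaller neighborhood of $x$.
\item Otherwise, in (2), take the local strong unstable disc of $x_n$. It lies in $W^{uu}(P)$.
\end{itemize}
Identify $T_{p_k}M$ with $T_{y_k}M$ by parallel transport. The disc $\Delta$ contains a point $\exp_{p_j}w_j$ with
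\[
w_j\in E^-_{y_j}\oplus E^c_{y_j},\qquad |w_j|\leq C\sqrt\kappa\,s_j .
\]
Here and below $C$ is independent of $\kappa$ and $t$.

We have $w_j\neq0$. In the first two cases this holds because the initial disc misses $P$. In the third, $w_j=0$ would imply $j\equiv j_*+n\pmod q$, and so $n>k_*$. Backward contraction along $W^{uu}$ would then give $\dist(x_{k_*},p_{j_*+k_*})\leq CC_\kappa t$, contrary to \eqref{eq.far}.

{\bf Step 6: approaching the periodic orbit.} Since $y_j\in G$, a $\delta$-chain of length $L$ joins $w_j$ to a fixed line in $H_1(y_{j+L})$. Continue it up to time $q$ by $w_{k+1}=e^{-3\e}Df\,w_k$. By \eqref{eq.H1} and Proposition \ref{pro.closing}(2),
\[
|w_{j+k}|\leq Ce^{(\chi-2\e)k}|w_j|\leq C\sqrt\kappa\,s_{j+k}.
\]
By Proposition \ref{pro.closing}(3), the first inequality of \eqref{eq.room} holds before time $q$ if $\kappa$ is small.

At time $q$, pass from $E^c_{y_q}$ to the nearby space $E^c_{y_0}$, and follow $Df$ up to $y_j$. This takes at most $C_\kappa$ steps. During these steps the vectors are at most $e^{-\e q}|w_j|$ for small $t$, so the inequality persists by Proposition \ref{pro.closing}(4). Now repeat the same round, with the same line in $H_1$. Successive rounds are proportional outside their first $L$ steps, with a ratio tending to $0$ with $t$. Hence all of \eqref{eq.room} holds.

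After enough rounds the vector is as small as we wish. Use Lemma \ref{lem.steer} once more, to reach a line of $E^c_{y_{j+L}}$ close to the tangent space of $W$. Then step onto $W$ and follow $g$ for $2N_0$ steps. Since $g$ is as close to $f$ as we wish, the whole sequence is a $3\delta$-chain of $g$ along $P$.

Lemma \ref{lem.group} and Step 5 give an admissible pseudotrajectory to $W$, starting in $B$ in (1) and in $W^{uu}(P)\setminus P$ in (2). Indeed, the tubes of Lemma \ref{lem.group} are close to $K$, so they miss $B$ and the tube of Step 5. All tubes miss $P$. Prolong the pseudotrajectory forwards, and in (2) also backwards, until the remaining half-orbits miss the tubes. Theorem \ref{thm.connect} turns it into an orbit without changing $g$ near $P$. This proves (1) and (2).
\end{proof}

\section{Strong stable connections}\label{sec.strong}
In this section, we collect four lemmas for the proof of Theorem \ref{thm.local}. The first is standard.

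\begin{lem}\label{lem.transition}
Let $\Gamma$ be a transverse homoclinic orbit of a hyperbolic periodic orbit $P$. After an arbitrarily small perturbation, there are periodic orbits homoclinically related to $P$ which tend to $P\cup\Gamma$ and whose exponents tend to those of $P$.
\end{lem}
\begin{proof}
Perturb the derivative at one point of $\Gamma$ so that the forward and backward Lyapunov flags are transverse. The splitting of $T_PM$ according to exponents then extends to a dominated splitting over $P\cup\Gamma$ and over nearby invariant sets. Take periodic orbits which follow $\Gamma$ once and stay longer and longer near $P$. In each bundle, the largest exponent is upper semicontinuous in the measure and the smallest is lower semicontinuous. They coincide for $P$.
\end{proof}

The second is close to results of Bonatti, Crovisier, D\'iaz and Gourmelon \cite{BCDG}.

\begin{lem}\label{lem.nondom}
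For each neighborhood $\U$ of $f$ there are a neighborhood $\V$ and an integer $\ell$ as follows. Let $g\in\V$ have a hyperbolic periodic orbit $R$ of index $i\geq2$ and period at least $3\ell$, with a homoclinic point and with $\lambda_{i-1}<\lambda_i$. If $R$ has no $\ell$-dominated splitting of index $i-1$, then $R$ has a strong homoclinic point for some $g'\in\U$ equal to $g$ near $R$.
\end{lem}
\begin{proof}
Take $\V$ and $\delta$ from Lemma \ref{lem.group}, and take $\ell$ large. Write $T_RM=E^{ss}\oplus E^1\oplus E^u$, where $E^1$ corresponds to $\lambda_i$. At some point of $R$ there are unit vectors $u\in E^1\oplus E^u$ and $v\in E^{ss}$ with $|Dg^\ell v|>\frac12|Dg^\ell u|$. We may assume $u\notin E^u$. Then, for large $n$, the vector $Dg^{-n}u$ is very long and its direction is very close to $E^1$.

If the homoclinic orbit is not strong, it approaches $R$ tangentially to $E^1$. One admissible jump takes a late point of it to $\exp(\tau Dg^{-n}u)$, with $|\tau|$ arbitrarily small. After $n$ iterates we are at distance $o(\tau)$ from $\exp(\tau u)$. Lemmas \ref{lem.exchange} and \ref{lem.group} lead from there to $W^{ss}_{i-1}(R)$ in less than one period. The tube of the first jump is much farther from $R$ than the others, so all tubes are disjoint. Apply Theorem \ref{thm.connect}.
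\end{proof}

The third lemma derives strong stable connections from volume expansion. The idea is that of Ruelle's folding entropy \cite{Ru}, and the measure is constructed as in Misiurewicz's proof of the variational principle.

\begin{lem}\label{lem.fold}
Let $Q$ be a quasi-attractor with a dominated splitting $E^s\oplus F$, where $E^s$ is uniformly contracted. Suppose that $\int\log|\det Df|_F|\,d\nu>0$ for every ergodic $\nu$ on $Q$. Then $E^s\neq0$, and $Q$ carries an ergodic measure of positive entropy for which $W^{ss}(y)\cap Q\neq\{y\}$ almost everywhere.
\end{lem}
\begin{proof}
Let $U_1\supset U_2\supset\cdots$ be small trapping regions shrinking to $Q$. Volume along $F$ is uniformly expanded. Thus the iterates of a disc in $U_1$ tangent to a thin cone about $F$ have volume growing at least like $e^{2hn}$, for some $h>0$. In particular $E^s\neq0$.

Call two points \emph{related} if they are $\e$-close and the vector joining them lies in a fixed closed thin cone about $E^s$. For small $\e$, related points remain related under backward iteration as long as they stay $\e$-close and in $U_1$. Two points of $Q$ whose forward iterates are all related lie on one strong stable leaf.

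Take a small disc $\Delta_j\subset U_j$ as above. Cover $U_1$ by finitely many small charts, and project in each along a fixed plane close to $E^s$. By the area formula, for some $n_j\geq j$ the disc $f^{n_j}(\Delta_j)$ contains a set $Z_j$ of at least $e^{hn_j}$ pairwise related points. Distinct points of $\Delta_j$ are not related, so $Z_j$ is $(n_j+1,\e)$-separated for $f^{-1}$. Let $\sigma_j$ be the uniform probability on $Z_j$, and let $\mu$ be a limit of $n_j^{-1}\sum_{k<n_j}f^{-k}_*\sigma_j$. It is an invariant measure on $Q$.

Take a finite partition $\alpha$ of diameter less than $\e$ with $\mu(\partial\alpha)=0$. Let $\xi_k(z)$ be the atom containing $f^{-k}(z)$. Then
\begin{equation}\label{eq.entropy}
\sum_{k<n_j}H_{\sigma_j}(\xi_{k+1}\mid\xi_0,\dots,\xi_k)\geq hn_j-\log\#\alpha .
\end{equation}
Let $S=\{y\in Q:W^{ss}(y)\cap Q\neq\{y\}\}$, an invariant Borel set. If the lemma fails, the restriction of $\mu$ to $S$ has zero entropy. So, given $\eta>0$, there is a rule that guesses the atom of $f^{-1}(y)$ from those of $y,\dots,f^l(y)$, for some $l$, and whose error set $W$ satisfies $\mu(\overline W\cap S)<\eta$.

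Let $A_m$ be the closure of the set of $y\in U_m$ with the following property: for some $y'\in U_m$, the points $f^k(y)$ and $f^k(y')$ are related for $0\leq k\leq m$, while $f^{-1}(y)$ and $f^{-1}(y')$ lie in different atoms. The sets $A_m$ decrease, and their intersection lies in $S\cup f(\partial\alpha)$. Hence $\mu(A_m\cap\overline W)<\eta$ for large $m$.

Now guess $\xi_{k+1}$ on $Z_j$ as follows. If $\xi_0,\dots,\xi_k$ determine it, use that value, and otherwise use the rule. For $j,k\geq m+l$, an error at $z$ requires $f^{-k}(z)\in A_m\cap\overline W$. This set is closed, so the mean probability of error is less than $\eta$ for large $j$ in our subsequence. For small $\eta$, Fano's inequality contradicts \eqref{eq.entropy}.
\end{proof}

The last lemma is in the spirit of Crovisier's central models \cite{C2}.

\begin{lem}\label{lem.center}
Let $K$ be a compact invariant subset of a quasi-attractor $Q$, with a dominated splitting $E^s\oplus E^1\oplus E^u$. Suppose that $\dim E^1=1$, $E^s$ is uniformly contracted and $E^u$ is uniformly expanded. For each small $\e>0$, one of the following holds.
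\begin{enumerate}[label=\textup{(\alph*)},leftmargin=0.8cm]
\item There is $\eta>0$ as follows. If $y\in K$, $\dist(f^n(y),y)<\eta$ and $Df^n_y$ preserves the local orientation of $E^1$, then $y,\dots,f^n(y)$ is $\e$-shadowed by a point $u=f^n(u)$ of $Q$.
\item $Q$ contains a nondegenerate arc, a Lipschitz graph of small slope over $E^1$, whose backward iterates stay within distance $\e$ of $K$.
\end{enumerate}
\end{lem}
\begin{proof}
Repeat the segment periodically, and write $f$ in exponential charts along it. Extend these maps, from balls of fixed radius, to global diffeomorphisms $f_k$ which are bounded $C^1$ small perturbations of linear maps preserving the splittings. We have $f_k(0)=O(\eta)$. The graph transform \cite{HPS} gives $n$-periodic invariant families of center-stable and center-unstable graphs. Comparison with the maps $f_k-f_k(0)$ shows that they pass within $O(\eta)$ of the origins. They intersect in invariant curves $\gamma_k$.

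The disc $W^{uu}_{\rm loc}(y)\subset Q$ meets the center-stable graph at a point of size $O(\eta)$. Its forward orbit under the $f_k$ is $O(\eta)$-close and asymptotic to that of a point $z\in\gamma_0$. Suppose that the orbit of $z$ stays in the balls of radius $\e'=\e e^{-\Lambda}/4$. The return map of $\gamma_0$ is increasing, so $z$ converges to a fixed point $u$ of it. This point belongs to $Q$ and is as required in (a).

So, if (a) fails, such orbits escape for arbitrarily small $\eta$. Let $I_k=\gamma_k\cap B(0,C\eta)$, with $C$ so large that $z\in I_0$ and $f_k(I_k)$ meets $I_{k+1}$. The union of the images of $I_{k-m},\dots,I_k$ in $\gamma_k$ is an arc. Take the least $m$ for which one of these arcs leaves the ball of radius $\e'$. This arc consists of endpoints of true orbit segments which start $O(\eta)$-close to $K$ and stay $\e$-close to $K$. As $\eta\to0$, the segments ending at a definite distance from the origin become arbitrarily long. Since $Q$ is a quasi-attractor, a limit of these arcs gives (b).
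\end{proof}

\section{Proof of Theorem \ref{thm.local}}\label{sec.main}
We first choose the residual sets. Fix a countable basis of open sets of $M$, closed under finite unions. For $U$ in the basis, the diffeomorphisms for which $U$ is trapping and contains a robust heterodimensional cycle form an open set. We take $f$ outside the boundaries of these sets, and satisfying Theorem \ref{thm.generic}.

In $\Diff^1(M)\times M$, the pairs $(g,y)$ with $y$ in the basin of a hyperbolic attractor form an open set. For $D$ in the basis, let $A_D$ be the $G_\delta$ set of pairs whose forward orbit visits $D$ infinitely often. We take $(f,x)$ outside the boundary of the first set and of every $\overline{A_D}$, and such that $Q=\omega(x)$ is a quasi-attractor. By (G3) and the Kuratowski--Ulam theorem, this allows a generic $f$ and a generic $x$.

Assume that both alternatives of the theorem fail. Then $Q$ is infinite and not hyperbolic. By Theorem \ref{thm.BD}, it has a trapping neighborhood $U$ such that the following hold.
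\begin{itemize}[leftmargin=1.1cm]
\item[\bf(P1)] For $(g,y)$ near $(f,x)$, the point $y$ is not in the basin of a hyperbolic attractor of $g$.
\item[\bf(P2)] No $g$ near $f$ has a neutral loop, or a cycle between periodic orbits of consecutive indices, with the periodic orbits in $U$.
\item[\bf(P3)] If $D$ meets $Q$, then $A_D$ is residual in a neighborhood of $(f,x)$.
\end{itemize}
Theorem \ref{thm.franks} allows us to raise a weak simple exponent to $0$ while keeping a strong homoclinic point. So (P2) implies:
\begin{itemize}[leftmargin=1.1cm]
\item[\bf(P4)] There is $\e_0>0$ such that, for $g$ near $f$, no hyperbolic periodic orbit in $U$ of index $i$ with $\lambda_i>-\e_0$ has a strong homoclinic point.
\end{itemize}
If $Q$ contains a periodic orbit, we fix one and call it $P_0$. Then $Q=H(P_0)$. By (G4) and (P2), all periodic orbits in $Q$ are homoclinically related saddles of the same index $i_0$. We call this the \emph{periodic case}. The argument for the first claim is similar to one of Potrie \cite{Po}.

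\begin{claim}\label{claim.exp}
In the periodic case there is $c_0>0$ such that all periodic orbits in $Q$ satisfy $\lambda_{i_0+1}\geq c_0$. If $Q$ has no dominated splitting of index $i_0$, they also satisfy $\lambda_{i_0}+\lambda_{i_0+1}\geq c_0$.
\end{claim}
Suppose that $R\subset Q$, $R\neq P_0$, has $\lambda_{i_0+1}$ very small. Multiply its derivative by a scalar slightly less than $1$ to make this exponent negative.

Suppose instead that there is no domination of index $i_0$, and that $\lambda_{i_0}+\lambda_{i_0+1}$ is very small or negative. By Lemma \ref{lem.transition}, we may assume that $R$ is very close to $Q$. Multiply by a scalar to make the sum negative. Then use Theorem \ref{thm.mix} to move these two exponents towards each other until both are negative.

In both cases Theorem \ref{thm.franks} keeps a transverse intersection of $W^u(P_0)$ with $W^s(R)$, and $R$ becomes hyperbolic of index greater than $i_0$. For a nearby generic diffeomorphism, (G3) gives $R\subset H(P_0)$. This is impossible for a sink, and for a saddle it contradicts (G4) and (P2).

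\begin{claim}\label{claim.split}
There is a dominated splitting $T_QM=E^s\oplus E^c\oplus E^u$, with $E^s$ uniformly contracted and $E^u$ uniformly expanded, such that $E^c$ has no dominated splitting and $\dim E^c\geq2$.
\end{claim}
If $Q$ has no periodic point, let $E^c$ be the first bundle of the finest dominated splitting which is not uniformly contracted, and use (G5).

In the periodic case, let $E^c$ be the bundle of the finest splitting which carries the exponent $\lambda_{i_0}$. If the sum $E^s$ of the earlier bundles were not uniformly contracted, (G6) and domination would give a periodic orbit in $Q$ of index less than $i_0$. If the sum $E^u$ of the later bundles were not uniformly expanded, (G6) for $f^{-1}$ would contradict Claim \ref{claim.exp}.

Shrink $U$ so that the splitting extends to the maximal invariant set of $U$ for all $g$ near $f$. Suppose that $\dim E^c=1$. Then these $g$ have no homoclinic tangency in $U$, and by (P2) no cycle between periodic orbits of different indices in $U$. The theorem of Crovisier and Pujals \cite{CP} says that a diffeomorphism which is not approximated by such tangencies or cycles is approximated by diffeomorphisms whose hyperbolic attractors have a dense union of basins. To apply it, we change the dynamics outside $U$.

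Take a smooth $f_1$ near $f$. By Shub's theorem \cite{Shub}, there is an arbitrarily $C^0$ small isotopy $\phi_\tau$ from the identity such that $\phi_1\circ f_1$ satisfies Axiom A and strong transversality. Multiply its generating vector field by a function equal to $0$ near $f_1(\overline U)$ and to $1$ on a fixed neighborhood of $M\setminus U$. Let $\psi$ be the resulting time-one map. Then $\psi\circ f_1=f_1$ on $U$, and $(\psi\circ f_1)^{-1}=(\phi_1\circ f_1)^{-1}$ near $M\setminus U$. So the chain recurrent set of $\psi\circ f_1$ outside $U$ is hyperbolic.

If $g$ is near $\psi\circ f_1$, then $\psi^{-1}\circ g$ is near $f$ and equals $g$ on $U$. Thus \cite{CP} applies to $\psi\circ f_1$. It gives diffeomorphisms arbitrarily close to $f$ for which basins of hyperbolic attractors are dense in $U$. This contradicts (P1) and proves the claim.

We put $d_s=\dim E^s$, $d_c=\dim E^c$ and $F=E^c\oplus E^u$.

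\begin{claim}\label{claim.periodic}
In the periodic case $i_0=d_s+1$. Moreover, for $g$ near $f$, no periodic orbit homoclinically related to the continuation of $P_0$ has a strong homoclinic point.
\end{claim}
Suppose that $i_0\geq d_s+2$, so that $Q$ has no domination of index $i_0-1$. By an arbitrarily small perturbation we construct an orbit $R$ of index $i_0$, arbitrarily close to $Q$, which has a homoclinic point and satisfies $\lambda_{i_0}>\max\{-\e_0,\lambda_{i_0-1}\}$.

If $i_0=d_s+d_c$, then $E^s\oplus E^c$ is not uniformly contracted. Use (G6) and Lemma \ref{lem.transition}, and make the spectrum simple by Theorems \ref{thm.mix} and \ref{thm.franks}. If $i_0<d_s+d_c$, take any periodic orbit in $Q$ close to $Q$. By Claim \ref{claim.exp}, the same two theorems allow us to raise $\lambda_{i_0}$ almost to $0$, with $\lambda_{i_0}+\lambda_{i_0+1}$ fixed. In both cases Lemma \ref{lem.nondom} contradicts (P4). Thus $i_0=d_s+1$.

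In particular, $Q$ has no domination of index $i_0$. For large $\ell$, fix a periodic orbit $R_1\subset Q$ without $\ell$-domination of this index. This property and the inequality $\lambda_{i_0}+\lambda_{i_0+1}>0$ persist for $g$ near $f$. Suppose that, for such a $g$, an orbit $R$ related to $P_0$ has a strong homoclinic point $z$.

Take a horseshoe containing $R$ and $R_1$ but not $z$. Apply Lemma \ref{lem.transition} to a homoclinic orbit of $R_1$ in it which passes very close to $R$. We obtain a periodic orbit $R'$ of large period with both properties of $R_1$. Its unstable and strong stable manifolds pass very close to $z$, so a small perturbation near $z$ gives it a strong homoclinic point. Theorems \ref{thm.mix} and \ref{thm.franks} now raise $\lambda_{i_0}(R')$ to $0$ and produce a neutral loop. This contradicts (P2) and proves the claim.

For an ergodic measure $\nu$ on $Q$, consider the finest dominated splitting over its support. Let $E^s_\nu$ be the sum of the bundles with only negative exponents, and $E^u_\nu$ the sum of those with only positive exponents. At most one bundle $E^c_\nu$ remains, and $E^c_\nu\subset E^c$.

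If $E^c_\nu=0$, then $\nu$ is a hyperbolic measure whose stable and unstable bundles form a dominated splitting. By \cite[Proposition 1.4]{C2}, it is a limit of periodic measures of index $\dim E^s_\nu$ in a homoclinic class containing its support. So we are then in the periodic case, and $\dim E^s_\nu=d_s+1$. If $E^c_\nu\neq0$ and $E^u_\nu$ is uniformly expanded, then $\nu$ is nonatomic by (G1) and satisfies (A).

\begin{claim}\label{claim.measure}
Suppose that $E^c_\nu\neq0$ and $E^u_\nu$ is uniformly expanded. Let $a$ be the mean exponent in $E^c_\nu$. Then either $a>0$, or $\dim E^c_\nu=1$ and $E^u_\nu\neq0$. Moreover $E^s_\nu=E^s$.
\end{claim}
If $a\leq0$ and $E^u_\nu=0$, Proposition \ref{pro.capture}(1) puts a point near $x$ in the basin of a sink, contrary to (P1). If $a\leq0$, $E^u_\nu\neq0$ and $\dim E^c_\nu\geq2$, then Proposition \ref{pro.capture}(2) applies, because $Q$ contains the strong unstable manifolds. This contradicts (P2). The first assertion follows, and in particular $a\geq0$.

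Suppose that $k=\dim E^s_\nu>d_s$. Then $Q$ has no domination of index $k$. Take $\V$ and $\ell$ from Lemma \ref{lem.nondom}, for a neighborhood in which (P4) holds. By \cite{BG}, domination of index $k$ is equivalent to a uniform exponential gap between the $k$-th and $(k+1)$-st smallest singular values of $Df^n$. So there is $z\in Q\setminus\operatorname{supp}\nu$ with the following property, after shrinking $\V$: no orbit of $g\in\V$ passing near $z$ has an $\ell$-dominated splitting of index $k$.

Apply Theorem \ref{thm.connect} to the neighborhood $\V$. No periodic point is isolated in $Q$, so we may assume that $z$ does not have period at most $N_0$. Choose a small ball $B(z,r)$ whose tube misses $\operatorname{supp}\nu$. Choose a basis element $D\ni z$ whose closure lies in the interior of $B(z,\theta_0r)$.

Some iterate of $x$ lies in $D$. By Proposition \ref{pro.capture}(1), there is $g$ arbitrarily close to $f$ with a saddle $P$ near $\operatorname{supp}\nu$, of index $k+1$ and with $\lambda_{k+1}>-\e_0$, such that $W^s(P)$ passes arbitrarily close to $x$. Hence $W^s(P)$ also meets $D$. These properties are open, so we may take $g$ generic. By (P3), a dense set of points near $x$ then visits $D$ infinitely often. Since $\overline{W^u(P)}$ is Lyapunov stable, it meets $\overline D$.

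Theorem \ref{thm.connect} now creates a homoclinic orbit of $P$. It passes through $B(z,r)$, for otherwise it would coincide with the unperturbed orbit in $W^u(P)$, which does. Make it transverse, and apply Lemmas \ref{lem.transition} and \ref{lem.nondom}. Here $\lambda_k<\lambda_{k+1}$ by the domination over $\operatorname{supp}\nu$. The result contradicts (P4) and proves the claim.

\begin{claim}\label{claim.all}
For every ergodic $\nu$ on $Q$, the bundle $E^u_\nu$ is uniformly expanded and $\int\log|\det Df|_F|\,d\nu>0$.
\end{claim}
Suppose that $E^u_\nu$ is not uniformly expanded. Among the ergodic measures on $\operatorname{supp}\nu$, take $\nu'$ with the largest number of nonpositive exponents. Then $E^u_{\nu'}$ is uniformly expanded, and $\nu'$ has a nonpositive exponent in $E^u_\nu$. By domination, $E^s_{\nu'}$ contains $E^s_\nu\oplus E^c_\nu$, whose dimension is at least $d_s+1$. If $E^c_{\nu'}\neq0$, this contradicts Claim \ref{claim.measure}. If $E^c_{\nu'}=0$, then $\dim E^s_{\nu'}\geq d_s+2$, which is also impossible.

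The inequality follows from Claim \ref{claim.measure} when $E^c_\nu\neq0$. When $E^c_\nu=0$, it follows from Claims \ref{claim.exp} and \ref{claim.periodic} by periodic approximation. This proves the claim.

\medskip
Lemma \ref{lem.fold} now gives an ergodic measure $\mu$ on $Q$, of entropy $h>0$, with $W^{ss}(y)\cap Q\neq\{y\}$ almost everywhere. We consider two cases.

\medskip
\noindent{\bf Case 1:} $\dim E^c_\mu\geq2$.

By Claims \ref{claim.measure} and \ref{claim.all}, $E^s_\mu=E^s$ and the mean exponent in $E^c_\mu$ is positive. Thus Proposition \ref{pro.capture}(2) applies to $f^{-1}$, with $E^+=E^s$. This contradicts (P2).

\medskip
\noindent{\bf Case 2:} $\dim E^c_\mu\leq1$.

Then $K=\operatorname{supp}\mu$ has a splitting $E^s\oplus E^1\oplus E^u_\mu$ as in Lemma \ref{lem.center}, and the exponent $\chi$ of $\mu$ in $E^1$ is nonpositive. We have $K\neq Q$ by Claim \ref{claim.split}.

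Suppose that Lemma \ref{lem.center}(b) holds for a small $\e$. The local strong unstable discs of the points of the arc form a continuous family contained in $Q$. By the Brouwer degree, every local strong stable disc passing near the midpoint of the arc meets this family. By (G2), take a periodic orbit $R$ very close to $Q$. Then $W^{ss}_{d_s}(R)$ contains a point $z\in Q$ whose backward orbit stays near $K$. Hence $R\subset Q$, and $z\notin R$ because $K\neq Q$. Since $W^u(R)$ is dense in $Q$, Theorem \ref{thm.connect} gives $R$ a strong homoclinic point by an arbitrarily small perturbation. This contradicts Claim \ref{claim.periodic}.

Thus Lemma \ref{lem.center}(a) holds for all small $\e$, and we are in the periodic case. Fix a small $\e$. Let $S$ be a set of positive measure whose points $y$ have a point of $Q\cap W^{ss}_{\rm loc}(y)$ at distance bounded below. Let $S'$ be a set of positive measure on which \eqref{eq.return} holds uniformly at scale $3\e$. Let $Y$ be a set of large measure on which the Birkhoff averages of $1_S$, $1_{S'}$ and $\log\|Df|E^1\|$ converge uniformly.

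We use Katok's count of returning segments \cite{K}, applied to an ergodic lift of $\mu$ to the orientation cover of $E^1$. For arbitrarily large $n$, it gives $e^{hn/2}$ points $y\in Y$ which are $(n,3\e)$-separated and satisfy the hypothesis of Lemma \ref{lem.center}(a). The corresponding periodic points $u\in Q$ are $(n,\e)$-separated. They satisfy
\begin{equation}\label{eq.selfsep}
\dist(f^k(u),f^l(u))\geq e^{-o(n)}\qquad(0\leq k<l<n).
\end{equation}
Indeed, a distance below $e^{-\beta n}$, for a fixed small $\beta>0$, would give two distinct blocks of length $\beta n/(6\Lambda)$ in the segment of $y$ which stay $3\e$-close. For large $n$, the first half of the earlier block visits $S'$. This contradicts \eqref{eq.return}.

\begin{claim}\label{claim.partner}
For one of these periodic orbits $R_n$, there are $u'\in R_n$ and $z\in Q\setminus\{u'\}$ such that $\dist(z,u')$ is exponentially small in $n$ and
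\[
\dist(z,W^{ss}_{\rm loc}(u'))=o(\dist(z,u')).
\]
\end{claim}
Suppose that $\chi<0$, and take any of the points $u$. The vector joining $f^k(u)$ to $f^k(y)$ is either in the unstable cone from time $k$ to time $n$, or outside it from time $0$ to time $k$. For small $\e$ it follows that its length is at most $e^{-\beta n}$ for $k\in[n/3,2n/3]$, with $\beta>0$ independent of $n$. Choose such a $k$ with $f^k(y)\in S$. Iterate $f^k(u)$ and the point provided by $S$ forwards $\lfloor\beta n/(3\Lambda)\rfloor$ times. The images are the required $u'$ and $z$.

Suppose that $\chi=0$. By the pigeonhole principle, two of the points $u$ are $e^{-hn/(3d)}$-close. They separate to distance $\e$ within $n$ backward iterates. While the vector joining them is outside the stable cone, it grows by a factor at most $e^{\gamma n}$, where $\gamma$ is as small as we wish when $\e$ is small and $n$ is large. So it enters the stable cone with length at most $e^{-hn/(4d)}$. After $\lfloor\sqrt n\rfloor$ further backward iterates it is still exponentially small, and its angle with $E^s$ tends to $0$. This proves the claim.

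By \eqref{eq.selfsep}, a ball about $z$ whose radius is a small fixed multiple of $\dist(z,u')$ defines a tube that misses $R_n$. Since $W^u(R_n)$ accumulates on $z$, Theorem \ref{thm.connect} gives diffeomorphisms $g_n\to f$, equal to $f$ near $R_n$, for which $R_n$ has a strong homoclinic point.

If $\chi=0$, then $\lambda_{i_0}(R_n)>-\e_0$ for small $\e$ and large $n$. This contradicts (P4).

If $\chi<0$, then $E^s\oplus E^1$ is exponentially contracted along the forward orbit of $u$, with constants independent of $n$. By domination, $u$ has stable and unstable discs of uniform size, both for $f$ and for $g_n$. Pass to a subsequence along which the points $u$ converge. For a fixed large $n_0$ and all much larger $n$, the orbit $R_n$ of $g_n$ is homoclinically related to the continuation of $R_{n_0}$, and hence to that of $P_0$. This contradicts Claim \ref{claim.periodic}.

Both cases are impossible, and Theorem \ref{thm.local} is proved. Corollary \ref{cor.global} follows because basins of attractors are open.\qed

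\section{The proof of Theorem \ref{thm.shadow}}
We use the observation of Abdenur and D\'iaz \cite{AD}. Let $f$ be generic with the shadowing property, and suppose that it has a robust heterodimensional cycle. Then one chain recurrence class contains periodic orbits $P$ and $P'$, where the index of $P$ is greater than that of $P'$. There are pseudotrajectories with arbitrarily small jumps which follow $P$ in the past and $P'$ in the future. An orbit shadowing one of them lies in $W^u(P)\cap W^s(P')$. But $\dim W^u(P)+\dim W^s(P')<d$, which contradicts (G1).

Hence neither $f$ nor $f^{-1}$ has a robust heterodimensional cycle. Corollary \ref{cor.global}, applied to both, proves the theorem.\qed

\begin{thebibliography}{99}
\bibitem{ABC} F. Abdenur, C. Bonatti and S. Crovisier, \emph{Nonuniform hyperbolicity for $C^1$-generic diffeomorphisms}, Israel J. Math. \textbf{183} (2011).
\bibitem{ABCDW} F. Abdenur, C. Bonatti, S. Crovisier, L. J. D\'iaz and L. Wen, \emph{Periodic points and homoclinic classes}, Ergodic Theory Dynam. Systems \textbf{27} (2007).
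\bibitem{AD} F. Abdenur and L. J. D\'iaz, \emph{Pseudo-orbit shadowing in the $C^1$ topology}, Discrete Contin. Dyn. Syst. \textbf{17} (2007).
\bibitem{BB} J. Bochi and C. Bonatti, \emph{Perturbation of the Lyapunov spectra of periodic orbits}, Proc. London Math. Soc. \textbf{105} (2012).
\bibitem{BG} J. Bochi and N. Gourmelon, \emph{Some characterizations of domination}, Math. Z. \textbf{263} (2009).
\bibitem{BV} J. Bochi and M. Viana, \emph{The Lyapunov exponents of generic volume-preserving and symplectic maps}, Ann. of Math. \textbf{161} (2005).
\bibitem{Bo} C. Bonatti, \emph{Towards a global view of dynamical systems, for the $C^1$-topology}, Ergodic Theory Dynam. Systems \textbf{31} (2011).
\bibitem{BC} C. Bonatti and S. Crovisier, \emph{R\'ecurrence et g\'en\'ericit\'e}, Invent. Math. \textbf{158} (2004).
\bibitem{BCDG} C. Bonatti, S. Crovisier, L. J. D\'iaz and N. Gourmelon, \emph{Internal perturbations of homoclinic classes: non-domination, cycles, and self-replication}, Ergodic Theory Dynam. Systems \textbf{33} (2013).
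\bibitem{BD} C. Bonatti and L. J. D\'iaz, \emph{Robust heterodimensional cycles and $C^1$-generic dynamics}, J. Inst. Math. Jussieu \textbf{7} (2008).
\bibitem{BLY} C. Bonatti, M. Li and D. Yang, \emph{On the existence of attractors}, Trans. Amer. Math. Soc. \textbf{365} (2013).
\bibitem{CMP} C. M. Carballo, C. A. Morales and M. J. Pacifico, \emph{Homoclinic classes for generic $C^1$ vector fields}, Ergodic Theory Dynam. Systems \textbf{23} (2003).
\bibitem{C1} S. Crovisier, \emph{Periodic orbits and chain-transitive sets of $C^1$-diffeomorphisms}, Publ. Math. IH\'ES \textbf{104} (2006).
\bibitem{C2} S. Crovisier, \emph{Partial hyperbolicity far from homoclinic bifurcations}, Adv. Math. \textbf{226} (2011).
\bibitem{CP} S. Crovisier and E. R. Pujals, \emph{Essential hyperbolicity and homoclinic bifurcations: a dichotomy phenomenon/mechanism for diffeomorphisms}, Invent. Math. \textbf{201} (2015).
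\bibitem{DW} T. Downarowicz and B. Weiss, \emph{Entropy theorems along times when $x$ visits a set}, Illinois J. Math. \textbf{48} (2004).
\bibitem{G} N. Gourmelon, \emph{A Franks' lemma that preserves invariant manifolds}, Ergodic Theory Dynam. Systems \textbf{36} (2016).
\bibitem{H} S. Hayashi, \emph{Connecting invariant manifolds and the solution of the $C^1$ stability and $\Omega$-stability conjectures for flows}, Ann. of Math. \textbf{145} (1997).
\bibitem{HPS} M. Hirsch, C. Pugh and M. Shub, \emph{Invariant manifolds}, Lecture Notes in Math. 583, Springer, 1977.
\bibitem{K} A. Katok, \emph{Lyapunov exponents, entropy and periodic orbits for diffeomorphisms}, Publ. Math. IH\'ES \textbf{51} (1980).
\bibitem{Ma} R. Ma\~n\'e, \emph{An ergodic closing lemma}, Ann. of Math. \textbf{116} (1982).
\bibitem{MP} C. A. Morales and M. J. Pacifico, \emph{Lyapunov stability of $\omega$-limit sets}, Discrete Contin. Dyn. Syst. \textbf{8} (2002).
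\bibitem{Mu} S. Murakami, \emph{Multidimensional $C^0$ transversality and the shadowing property for Axiom A diffeomorphisms}, arXiv:2407.06588.
\bibitem{OW} D. Ornstein and B. Weiss, \emph{Entropy and data compression schemes}, IEEE Trans. Inform. Theory \textbf{39} (1993).
\bibitem{PS} S. Yu. Pilyugin and K. Sakai, \emph{$C^0$ transversality and shadowing properties}, Proc. Steklov Inst. Math. \textbf{256} (2007).
\bibitem{PT} S. Yu. Pilyugin and S. Tikhomirov, \emph{Lipschitz shadowing implies structural stability}, Nonlinearity \textbf{23} (2010).
\bibitem{Po} R. Potrie, \emph{Generic bi-Lyapunov stable homoclinic classes}, Nonlinearity \textbf{23} (2010).
\bibitem{Pu} C. Pugh, \emph{The closing lemma}, Amer. J. Math. \textbf{89} (1967).
\bibitem{Ro} C. Robinson, \emph{Stability theorems and hyperbolicity in dynamical systems}, Rocky Mountain J. Math. \textbf{7} (1977).
\bibitem{Ru} D. Ruelle, \emph{Positivity of entropy production in nonequilibrium statistical mechanics}, J. Stat. Phys. \textbf{85} (1996).
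\bibitem{Shi} K. Shinohara, \emph{Research announcement: Smale's density conjecture for closed surfaces}, arXiv:2612.38885.
\bibitem{Shub} M. Shub, \emph{Structurally stable diffeomorphisms are dense}, Bull. Amer. Math. Soc. \textbf{78} (1972).
\bibitem{W1} X. Wang, \emph{On the dominated splitting of Lyapunov stable aperiodic classes}, Nonlinearity \textbf{28} (2015).
\bibitem{W2} X. Wang, \emph{Hyperbolicity versus weak periodic orbits inside homoclinic classes}, Ergodic Theory Dynam. Systems \textbf{38} (2018).
\bibitem{Wen} L. Wen, \emph{A uniform $C^1$ connecting lemma}, Discrete Contin. Dyn. Syst. \textbf{8} (2002).
\bibitem{YY} F. Yang and J. Yang, \emph{Aperiodic classes, Newhouse phenomenon and the strong Palis conjecture}, research announcement, arXiv:2612.26711.
\end{thebibliography}
\end{document}
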